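\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ii}{{\rm i}}
\newcommand{\ee}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\title{Planar Orthogonal Polynomials at Cusps\\ and the Painlev\'e I Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotics of planar orthogonal polynomials when the droplet has cusps, for a general real-analytic potential and cusps of any order. The polynomials, their norms and the local statistics of the Coulomb gas are governed by the Painlev\'e I hierarchy, as predicted in the theory of quantized Hele-Shaw flow. At the cusps that require a cut-off, among them the generic $3/2$ cusp, the equation acquires a source term.
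\end{abstract}

\section{Main Result}

For a real potential $Q$ and a large integer $N$, let $p_n$ be the monic polynomial of degree $n$ determined by
\begin{equation}\label{orth}
\int_{\Sigma_N}p_n\,\overline{p_k}\;\ee^{-NQ}\,\dd A=h_n\delta_{nk}.
\end{equation}
Here $\dd A$ is Lebesgue measure, and $\Sigma_N$ is the whole plane or a cut-off region, see Definition \ref{def-support}.

These polynomials solve the determinantal Coulomb gas in the plane. They also quantize Hele-Shaw flow: as $n$ increases, the region filled by $n$ particles, called the \emph{droplet}, grows by Darcy's law \cite{TBAZW}. The flow can form cusps in finite time. A central prediction of the theory is that, at finite $N$, the cusps are resolved by the Painlev\'e I equation and its higher analogues \cite{TWZ,Te}; see also \cite{LTW}.

Lee and Yang \cite{LY}, motivated in part by this flow, found a Riemann--Hilbert problem for Gaussian weights with point charges, and they later derived strong asymptotics for fixed charges \cite{LY2}. For general potentials, the expansions of Hedenmalm and Wennman \cite{HW,He} require a smooth boundary. The merging of two boundary arcs leads to Painlev\'e II in the model with one charge \cite{BBLM,KLY}. The cubic potential was studied before and after its cusps form in \cite{BK,KT}, with the area integral replaced by contour integrals. The closest result at a cusp is due to Ameur, Kang, Makarov and Wennman \cite{AKMW}. They showed that the usual rescaling at the tip has a trivial limit, and they studied the limits further inside the cusp. To our knowledge the Painlev\'e I prediction has not been proved for any positive planar weight.

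We prove it for general real-analytic potentials. Some notation is needed first. Write $\Delta=\partial\dbar$. Let $S$ be a closed Jordan domain with boundary $\Gamma$ and exterior $\Omega$. Let $\phi$ map $\Omega$ conformally onto $\{|w|>1\}$, with $\phi(z)=z/r+O(1)$ and $r>0$. We assume that $Q$ is real-analytic and $\Delta Q>0$ near $S$. Let $\cQ$ and $\mathcal H$ be the bounded holomorphic functions in $\Omega$, real at infinity, whose real parts on $\Gamma$ are $Q$ and $\frac14\log\Delta Q$. Put
\[
A=\sqrt{\phi'}\,\ee^{\mathcal H},\qquad
\check Q=\begin{cases}Q&\text{on }S,\\ \re\cQ+2\log|\phi|&\text{on }\Omega.\end{cases}
\]
We assume that $S$ is a droplet, which means that $\check Q$ is $C^1$. Then $\check Q$ is subharmonic. In accordance with Sakai's regularity theory \cite{Sa}, we also assume that $\phi^{-1}$ is analytic across the unit circle. Let $w_1,\dots,w_l$, $l\ge1$, be the zeros of its derivative on the circle. They are simple by univalence, and their images $z_1,\dots,z_l$ are the cusps of $S$.

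\begin{lemma}\label{lem-form}
For each cusp $z_j$ there are an integer $m\ge1$, a conformal coordinate $\zeta=x+\ii y$ on a small disk $D_j$ with $\zeta(z_j)=0$, and a holomorphic function $V$ on $D_j$ with the following properties. Let $t=\sqrt\zeta$ and $a=\Delta Q(z_j)/|\zeta'(z_j)|^2$. In $D_j$ the droplet is $\{x\le0,\ y_-(x)\le y\le y_+(x)\}$ with $y_\pm\sim\pm|x|^{m+1/2}/(2a)$, and
\begin{align}
\cQ+2\log\phi&=V+(-1)^{m+1}\tfrac{4}{2m+3}\,t^{2m+3},\label{form1}\\
R:=Q-\re V&=2ay^2\big(1+O(|\zeta|)\big)+O\big(|x|^{2m+1}+|x|^{m+1}|y|\big),\label{form2}\\
\log(\phi/w_j)&=\gamma(\zeta)\,t+\lambda(\zeta),\qquad A=t^{-1/2}\alpha(t).\label{form3}
\end{align}
Here $\gamma,\lambda,\alpha$ are holomorphic, $\gamma_j:=\gamma(0)>0$, $\lambda(0)=0$ and $\alpha(0)\ne0$.
\end{lemma}

We call $m$ the \emph{order} of the cusp, and we assume that all the cusps have the same order. The dependence of $\zeta,V,a,\alpha$ on $j$ is not displayed. Set
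\[
\delta=N^{-1/(2m+3)},\qquad\text{so that}\qquad N^{-1/2}\le N^{-1/10}\delta^2 .
\]
By Lemma \ref{lem-form}, $Q-\check Q$ has the sign $(-1)^m$ on the ray $y=0$, $x>0$. Thus only even orders occur in the model on the whole plane. A cusp of odd order needs a cut-off, as in \cite{EF}.

\begin{definition}\label{def-support}
Let $\Sigma$ be a closed set containing a neighborhood of $S\setminus\{z_1,\dots,z_l\}$. Suppose that $Q$ is lower semicontinuous on $\Sigma$, that $Q>\check Q$ on $\Sigma\setminus S$, and that $Q\ge(2+c)\log|z|$ for large $z\in\Sigma$ and some $c>0$.

If $m$ is even, we require $D_j\subset\Sigma$ and put $\Sigma_N=\Sigma$, $\omega=\infty$. The main case is $\Sigma=\CC$.

If $m$ is odd, we require $\Sigma\cap D_j=\{x\le0\}$. We fix $0<\omega<\infty$ and obtain $\Sigma_N$ by adding to $\Sigma$ the sets $\{z\in D_j:x\le\omega\delta^2\}$.
\end{definition}

\begin{definition}\label{def-model}
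Let $k=\sqrt\xi$, $\vartheta=\pi/(2m+3)$ and
\[
\theta(k;s)=(-1)^{m+1}\tfrac{2}{2m+3}\,k^{2m+3}+sk,\qquad
P=\begin{bmatrix}k^{-1/2}\ee^{\theta}&k^{-1/2}\ee^{-\theta}\\ k^{1/2}\ee^{\theta}&-k^{1/2}\ee^{-\theta}\end{bmatrix}.
\]
The \emph{lenses} are the sectors $\pi-\vartheta<\pm\arg\xi<\pi$. For a matrix or row $M$, put $\widehat M=M\left[\begin{smallmatrix}1&0\\\mp\ii&1\end{smallmatrix}\right]$ in the lenses and $\widehat M=M$ elsewhere. The \emph{model problem} asks for $M(\xi;s)=\left[\begin{smallmatrix}f&g\\f_2&g_2\end{smallmatrix}\right]$ such that
\[
\left\{\begin{array}{l}
M\text{ is holomorphic off the closure of }(-\infty,\omega),\text{ with }M=O(\log|\xi-\omega|)\text{ at }\omega;\\[3pt]
M_+=M_-\left[\begin{smallmatrix}1&-\ii\\0&1\end{smallmatrix}\right]\text{ on }(-\infty,\omega);\\[3pt]
X:=\widehat MP^{-1}=I+O(1/\xi)\text{ as }\xi\to\infty.
\end{array}\right.
\]
The first column of $M$ is entire. We put $H(s)=\lim_{\xi\to\infty}\xi X_{12}$ and $u=-2H'$.
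\end{definition}

The Gelfand--Dickey polynomials $\mathcal L_i[u]$ are defined by requiring that the series $\mathcal L=1+\sum_{i\ge1}\mathcal L_i\xi^{-i}$ satisfy
\begin{equation}\label{GD}
\mathcal L_s^2-2\mathcal L\mathcal L_{ss}+4(\xi-u)\mathcal L^2=4\xi .
\end{equation}

\begin{theorem}\label{thm1}
The model problem has a unique solution for every real $s$. The function $u$ is real and has no poles on $\RR$. Moreover
\begin{equation}\label{string}
f_{ss}=(\xi-u)f,\qquad (-1)^{m+1}\mathcal L_{m+1}[u]+\frac s2=\frac{f(\omega;s)^2}{4\pi},
\end{equation}
where the last term is absent if $\omega=\infty$. All zeros of $f(\cdot\,;s)$ are real.
\end{theorem}

For even $m$, \eqref{string} is the $m$th equation of the Painlev\'e I hierarchy. At the $5/2$ cusp and at the $3/2$ cusp it reads, respectively,
\[
u''''+10uu''+5(u')^2+10u^3=16s,\qquad u''+3u^2+4s=\tfrac2\pi f(\omega;s)^2 .
\]
To state the main results, let
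\[
\nu=n-N,\qquad s_j=\gamma_j\nu\delta,\qquad \Lambda=\pi\sqrt{2\pi/N},\qquad \kappa_n=A(\infty)\,r^{-n}\ee^{N\cQ(\infty)/2}.
\]

\begin{theorem}\label{thm2}
There is $c>0$ such that, for every $L$ and uniformly for $|\nu|\le L/\delta$,
\begin{equation}\label{norm}
h_n=\frac{\Lambda}{\kappa_n^2}\Big(1-\delta\sum_{j=1}^l\gamma_jH(s_j)+O(\delta^{1+c})\Big).
\end{equation}
Near $z_j$, uniformly for $\zeta/\delta^2$ in compact subsets of $\CC$,
\begin{equation}\label{local}
\frac{p_n(z)}{\sqrt{h_n}}=\frac{\alpha(0)\,w_j^{\nu}}{\sqrt{\delta\Lambda}}\;\ee^{NV(z)/2}\Big(f(\zeta/\delta^2;s_j)+O(\delta^c)\Big).
\end{equation}
In particular, if $s_j\to s$, the zeros of $p_n$ in the variable $\zeta/\delta^2$ converge to those of $f(\cdot\,;s)$.
\end{theorem}

The Coulomb gas consists of $n$ particles $\mathsf z_i\in\Sigma_N$ with density proportional to $\prod_{i<k}|\mathsf z_i-\mathsf z_k|^2\prod_i\ee^{-NQ(\mathsf z_i)}$. Its partition function is $n!\,Z_n$, where $Z_n=h_0\cdots h_{n-1}$.

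\begin{theorem}\label{thm3}
Let $|\nu|\le L/\delta$ and $\tau(s)=\exp(-\int_0^sH)$, so that $u=2(\log\tau)''$. Then
\begin{equation}\label{partition}
\frac{Z_n}{Z_N}=\Big(\frac{\Lambda}{\kappa_N^2}\Big)^{\nu}r^{\nu(\nu-1)}\prod_{j=1}^l\tau(s_j)\;\big(1+O(\delta^c)\big).
\end{equation}
Suppose that $s_j\to s$, and give the particles in $D_j$ the coordinates $\xi=x/\delta^2$, $\upsilon=2\sqrt{aN}\,y$. Their correlation functions converge locally uniformly on $(-\infty,\omega)\times\RR$ to
\[
\det\big[\mathbb K(\xi_i,\xi_k)\big]\prod_i\frac{\ee^{-\upsilon_i^2/2}}{\sqrt{2\pi}},\qquad
\mathbb K(\xi,\xi')=\frac1{4\pi}\int_{-\infty}^sf(\xi;s')f(\xi';s')\,\dd s'.
\]
For $\xi_0<\omega$, the probability that all particles in $D_j$ have $\xi\le\xi_0$ tends to $\det(1-\mathbb K)_{L^2(\xi_0,\omega)}$.
\end{theorem}

\noindent{\bf Remark.} For even $m$ the model problem is, after rescaling, that of Claeys and Vanlessen \cite{CV1} and Claeys \cite{Cl}, and Theorem \ref{thm1} is essentially known. The limits in Theorem \ref{thm3} are then those found at singular edges of Hermitian ensembles \cite{CV2,CIK}. So the tip of a planar droplet fluctuates on the scale $N^{-2/(2m+3)}$ by a higher-order Tracy--Widom law. For odd $m$, \eqref{string} is a form of the string equation of Dalley, Johnson and Morris \cite{DJM}. A source term is unavoidable when $m=1$, since every real solution of Painlev\'e I has real poles.

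The basic example with $m=1$ is $Q=2|z|^2-\frac23\re z^3$, $\phi^{-1}(w)=w+1/(2w^2)$. For $5/2$ cusps see \cite{Ho,AKMW}. The weights of \cite{LY}, with charges proportional to $N$, are covered whenever their droplet is as above.

\medskip
By \eqref{norm}, for $\delta^{c-1}\ll i\ll\delta^{-1}$,
\[
\frac1i\log\frac{h_{n+i}}{h_n}=\log r^2+\frac{\delta^2}2\sum_j\gamma_j^2\,u(s_j)+o(\delta^2).
\]
This is the predicted law for the quantized conformal radius, averaged over $i$ consecutive degrees. We do not prove it for $i=1$, and we do not treat the other flows of the hierarchy, which come from varying $Q$.

The proof does not use a Riemann--Hilbert problem for $p_n$. From the two columns of $M$ we build an approximate polynomial $F$ and an approximate representative $G$ of the leading coefficient, and we show that they nearly coincide. The duality is that of the $\dbar$-problem of Its and Takhtajan \cite{IT}. The error-function cut-off along the smooth part of $\Gamma$ is taken from \cite{He}, and the use of local parametrices and a vanishing lemma follows \cite{DKMVZ}.

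\section{Proof of Theorem \ref{thm1}}

For real $s$ and large $\xi$ we have $\re\theta\ge0$ in the lenses, and $\re\theta\ge c|k|^{2m+3}$ on the rays $\arg\xi=\pm(\pi-\vartheta)$. For even $m$, $\theta\le-ck^{2m+3}$ on the positive ray.

\begin{lemma}\label{lem-vanish}
Let $s$ be real. Suppose that a row $(f,g)$ satisfies the first two conditions of the model problem, and that the entries of $\widehat{(f,g)}$ are $O(k^{-3/2}\ee^{\theta})$ and $O(k^{-3/2}\ee^{-\theta})$. Then $f=g=0$.
\end{lemma}

\begin{proof}
Since $\re\theta\ge0$ in the lenses, $f=O(k^{-3/2}\ee^\theta)$ in all directions. The same holds for $f^*(\xi)=\overline{f(\bar\xi)}$. Hence $f^*g=O(|\xi|^{-3/2})$, and Cauchy's theorem gives
\[
0=\int_{-\infty}^\omega f^*(g_+-g_-)\,\dd\xi=-\ii\int_{-\infty}^\omega|f|^2\,\dd\xi .
\]
So $f=0$ and $g$ is entire. In the lenses $g$ now obeys both of the assumed bounds. Therefore $k^{1/2}\ee^{\theta(k)}g(k^2)$ is bounded in the sector $|\arg k|\le(\pi+\vartheta)/2$, and is $O(\ee^{-c|k|^{2m+3}})$ on its boundary rays. The logarithm of its modulus is not integrable for harmonic measure, so the function vanishes.
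\end{proof}

\noindent\textbf{Existence.} On the negative axis both $\widehat M$ and $P$ have the jump matrix $\left[\begin{smallmatrix}0&-\ii\\-\ii&0\end{smallmatrix}\right]$. Near infinity, $X$ therefore jumps only on the rays $\arg\xi=\pm(\pi-\vartheta)$ and, for even $m$, on the positive ray. These jumps are $I+O(\ee^{-c|\xi|^{m+3/2}})$, locally uniformly for complex $s$.

Keep only the parts of the rays with $|\xi|>\varrho$, where $\varrho$ is large. The resulting small-norm problem has a solution close to $I$ for $|\xi|>2\varrho$. It gives a matrix $M^\infty$ with all the required properties in that region. In $|\xi|<3\varrho$ the matrix
\[
M^0=\begin{bmatrix}1&-\ii\,\mathcal C\\0&1\end{bmatrix},\qquad \mathcal C(\xi)=\frac1{2\pi\ii}\int_{-4\varrho}^{\min(\omega,4\varrho)}\frac{\dd v}{v-\xi},
\]
has the required jump. So $M^\infty(M^0)^{-1}$ is holomorphic and invertible in $2\varrho<|\xi|<3\varrho$, and its determinant has winding number zero. Birkhoff's factorization theorem \cite{CG} gives
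\[
\operatorname{diag}(\xi^{-i},\xi^{i})\,T_\infty M^\infty=T_0M^0,\qquad i\ge0,
\]
with $T_0$ holomorphic and invertible inside, and $T_\infty$ holomorphic and invertible outside, including at infinity. If $i>0$, the first row contradicts Lemma \ref{lem-vanish}. Hence $i=0$, and the normalization $T_\infty(\infty)=I$ gives $M$.

Uniqueness follows from Lemma \ref{lem-vanish}. The matrix $\overline{M(\bar\xi)}$ is also a solution, so $f$ and $H$ are real on the real axis. A factorization with zero indices is stable and depends analytically on parameters. Thus $M$ is holomorphic in $s$ near $\RR$, and $f$ and $H$ are analytic in $\omega$ when $\omega<\infty$.

By Cauchy's formula, $X$ has an asymptotic expansion in powers of $1/\xi$, which can be differentiated in $\xi$ and $s$. Apply the formula in $|\xi|>\varrho$ and discard the integrals over the rays, which may be rotated slightly. For every large $\varrho$ this gives a matrix $X^\sharp$, holomorphic in $s$ and in $\varrho<|\xi|\le\infty$, with
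\begin{equation}\label{sharp}
X-X^\sharp=O\big(\ee^{-c\varrho^{m+3/2}}\big),\qquad|\xi|\ge2\varrho .
\end{equation}
Put $b_1(k)=X_{11}(k^2)+kX_{12}(k^2)$ and $b_2(k)=X_{22}(k^2)+X_{21}(k^2)/k$. Then
\begin{equation}\label{bs}
\widehat M=\begin{bmatrix}k^{-1/2}\ee^\theta b_1(k)&k^{-1/2}\ee^{-\theta}b_1(-k)\\ k^{1/2}\ee^\theta b_2(k)&-k^{1/2}\ee^{-\theta}b_2(-k)\end{bmatrix},\qquad
\begin{aligned}b_1&=1+H/k+O(k^{-2}),\\ b_2&=1+O(k^{-2}).\end{aligned}
\end{equation}

\noindent\textbf{The equations.} By \eqref{bs} and $u=-2H'$, the row $(\partial_s^2-\xi+u)(f,g)$ satisfies Lemma \ref{lem-vanish}. Hence $f$ and $g$ solve the first equation in \eqref{string}. The Wronskian $f_sg-fg_s$ is entire and tends to $2$, so it equals $2$. It follows that the expansion $\mathcal L$ of $kfg=b_1(k)b_1(-k)$ satisfies \eqref{GD}.

The function $\frac12(f_\xi g-fg_\xi)$ has no jump. If $\omega<\infty$, then $g+f\log(\xi-\omega)/(2\pi)$ is holomorphic at $\omega$. So this function has at most a simple pole at $\omega$, with residue $f(\omega;s)^2/(4\pi)$. It is unchanged when $f$ is replaced by $f\mp\ii g$. By \eqref{bs}, its expansion in all directions is
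\[
\Big((-1)^{m+1}\xi^m+\frac s{2\xi}\Big)\mathcal L+O(\xi^{-2}).
\]
The coefficient of $1/\xi$ equals the residue. This is the second equation in \eqref{string}.

Finally, if $f(\xi_0)=0$, then $fg/(\xi-\xi_0)=O(|\xi|^{-3/2})$. As in Lemma \ref{lem-vanish}, $\int_{-\infty}^\omega f^2\,\dd\xi/(\xi-\xi_0)=0$. The imaginary part shows that $\xi_0$ is real. \qed

\section{Proof of Theorem \ref{thm2}}

Throughout, $|\nu|\le L/\delta$, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to the measure in \eqref{orth}. A quantity is \emph{negligible} if it is $O(N^{-K})$ for every $K$. We put $d_N=N^{-1/2}\log N$.

\subsection{Several Lemmas}

\begin{proof}[Proof of Lemma \ref{lem-form}]
As functions of $w=\phi(z)$, both $\cQ$ and $\mathcal H$ continue across the unit circle, because their real parts are real-analytic there. Near $w_j$, $z-z_j$ is the square of a holomorphic coordinate $t$. Split $\cQ+2\log\phi=V+O_1$ into its even and odd parts in $t$. Then $V$ is holomorphic in $z$. Since $\check Q$ is $C^1$,
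\begin{equation}\label{onGamma}
R=\re O_1,\qquad 2\partial R=\dd O_1/\dd z\qquad\text{on }\Gamma .
\end{equation}
As $\partial R$ is Lipschitz and $\dd O_1/\dd z$ is odd, $\dd O_1/\dd z=O(t^3)$. So $\nabla R(z_j)=0$, and the Hessian of $R$ annihilates the tangent of the cusp. Since $\Delta R>0$, the derivative of $R$ in the perpendicular direction vanishes exactly on a smooth curve. That curve cannot contain both arcs of $\Gamma$ at $z_j$, so $O_1\not\equiv0$.

We can therefore choose the coordinate $\zeta=t^2$ so that $O_1=c_0t^{2m+3}$, with $m\ge1$ and $|c_0|=4/(2m+3)$, and so that $\Gamma$ is tangent to the negative axis, with $t>0$ on the positive axis. Then
\begin{equation}\label{Morse}
R=R_0(x)+(y-Y(x))^2R_1(x,y),\qquad R_1(0,0)=2a,\quad Y=O(x^2),
\end{equation}
with analytic $R_0,R_1,Y$. On the two arcs $y=y_\pm(x)$ we have $t\sim\pm\ii|x|^{1/2}$, and $y_+>y_-$ by univalence.

By \eqref{onGamma}, $R_x-\ii R_y=(m+\frac32)c_0t^{2m+1}$ on the arcs. Hence $y_\pm-Y=O(|x|^{m+1/2})$ and $R_x=R_0'+o(|x|^{m+1/2})$. The function $R_0'$ is the same on both arcs, while $t^{2m+1}$ changes sign to leading order. So $c_0$ is real. The imaginary part and $y_+>y_-$ then show that $c_0$ has the sign $(-1)^{m+1}$ and that $y_\pm-Y\sim\pm|x|^{m+1/2}/(2a)$.

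The first identity in \eqref{onGamma} now reads
\[
R_0(x)+O(|x|^{2m+1})=\pm2|x|^{m+1/2}y_\pm\,(1+o(1)).
\]
Subtracting the two cases gives $Y=O(|x|^{m+1/2})$, so $Y=O(x^{m+1})$ by analyticity. It follows that $R_0=O(x^{2m+1})$. This proves \eqref{form1}, \eqref{form2} and the description of $S$.

For \eqref{form3}, note that $\log\phi$ is holomorphic in $t$ with nonzero derivative, and that its real part vanishes on $\Gamma$ and is positive in $\Omega$.
\end{proof}

Let $U=Q-\check Q$ in $\Omega$, continued analytically across the smooth part of $\Gamma$. It vanishes to second order on $\Gamma$. In $D_j\cap\{x<0\}$, let $U_\pm$ and $\phi_\pm$ be the continuations from above and from below, given by $t=\pm\ii\sqrt{-\zeta}$. For $x\ge0$ put $U_\pm=U$, $\phi_\pm=\phi$ and $y_\pm=0$. Write $x_+=\max(x,0)$.

\begin{lemma}\label{lem-U}
For $x<0$ we have $U_\pm=(y-y_\pm)^2a_\pm$, with $a_\pm=2a+O(|t|)$ and $\nabla a_\pm=O(|x|^{-1/2})$. On $\Sigma_N\cap D_j$,
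\begin{equation}\label{lower}
NU_\pm-2\nu\log|\phi_\pm|\ge cN\big((y-y_\pm)^2+x_+^{m+3/2}\big)-C .
\end{equation}
\end{lemma}

\begin{proof}
We have $U=R-c_0\re t^{2m+3}$. So $U_{yy}=4a+O(|t|)$, and the third derivatives of $U$ are $O(1/|t|)$. Taylor's formula in $y$ gives the first claim.

For $x\ge0$, \eqref{Morse} gives $U(x,0)=-c_0x^{m+3/2}+O(x^{2m+1})$ and $U_y(x,0)=O(x^{m+1})$. Convexity in $y$ yields \eqref{lower} for $\nu=0$. Here $c_0<0$ if $m$ is even, and $Nx_+^{m+3/2}$ is bounded on $\Sigma_N$ if $m$ is odd.

Finally, $\big|\log|\phi_\pm|\big|\le C(x_+^{1/2}+|y-y_\pm|^{1/2})$. After multiplication by $L/\delta$ this is absorbed in \eqref{lower}, because $\delta^{-(2m+3)}=N$ and $\delta^{-4}\le N$.
\end{proof}

Away from the cusps the corresponding bound is immediate. The function $NU-2\nu\log|\phi|$ is at least $cN\dist(z,\Gamma)^2-C$ near $\Gamma$, and at least $cN\log(2+|z|)$ on the rest of $\Sigma_N\setminus S$.

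\begin{lemma}\label{lem-poly}
Let $q$ be a polynomial of degree at most $N+\nu'$, where $-N\le\nu'\le L/\delta$.
\begin{enumerate}
\item[(a)] $|q|^2\ee^{-NQ}\le CN\|q\|^2$ at the points near $S$ whose $N^{-1/2}$-neighborhood lies in $\Sigma_N$.
\item[(b)] In $\Omega$,
\[
|q|^2\le C\|q\|^2\,\ee^{N\check Q}|\phi|^{2\nu'}\min\Big(N,\ \frac{\sqrt N\,|\phi'|}{1-|\phi|^{-2}}\Big).
\]
\item[(c)] For fixed $\varrho$ and $|\zeta|\le\varrho\delta^2$,
\[
\delta^2N^{-1/2}|q|^2\ee^{-N\re V}\le C\,\ee^{c\min(\nu'\delta,\,0)}\,\|q\|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On a disk of radius $N^{-1/2}$, $NQ$ is within $O(1)$ of a harmonic function. So $|q|^2\ee^{-NQ}$ at the center is at most a constant times its mean over the disk. This gives (a).

It applies at every point of $\Gamma$, and integration along $\Gamma$ gives $\int_\Gamma|q|^2\ee^{-NQ}|\dd z|\le C\sqrt N\|q\|^2$. The two bounds in (b) are the maximum principle for $q\,\ee^{-N\cQ/2}\phi^{-N-\nu'}$, and the pointwise Hardy space bound for this function divided by $\sqrt{\phi'}$, in the variable $w$.

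For (c), put $\xi=\zeta/\delta^2$ and take the circle of radius $2\varrho+2$ about the given point. The function $N(\check Q-\re V)$ is bounded on it. The points of the circle with $|\im\xi|\ge\delta^{1/2}$ lie in $\Omega$, and there $c\delta|\im\xi|\le\log|\phi|\le C\delta$ and $|\phi'|\le C/\delta$. By (b), the left side of (c) at those points is at most
\[
C\|q\|^2\,|\im\xi|^{-1}\exp\big(c\min(\nu'\delta,0)\,|\im\xi|\big).
\]
The remaining arcs have length $O(\delta^{1/2})$, and on them (a) and (b) give the bound $N^C\|q\|^2$. The logarithm of the left side is subharmonic, and averaging it over the circle proves (c).
\end{proof}

\subsection{Two Trial Functions}

For odd $m$ we use the model with $\omega$ replaced by $\omega'=\omega-d_N/\delta^2$. This changes $f$ and $H$ by $O(N^{-1/10}\log N)$ on compact sets, which is allowed in Theorem \ref{thm2}.

Put $k=t/\delta$, $\xi=k^2$ and $s(\zeta)=\nu\delta\gamma(\zeta)$. Unless another argument is shown, the model functions are evaluated at $(\xi;s(\zeta))$. Fix $\epsilon>0$ so small that for $|t|<3\epsilon$ the value $s(\zeta)$ stays in the region where $M$ is defined. By \eqref{form1} and \eqref{form3},
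\begin{equation}\label{Pi}
\phi^n\ee^{N\cQ/2}=\Pi\,\ee^{\theta(k;s(\zeta))},\qquad \Pi=w_j^\nu\,\ee^{NV/2+\nu\lambda(\zeta)} .
\end{equation}
Define $\tilde\alpha$ by $\phi'/(\phi A)=t^{-1/2}\tilde\alpha(t)$. Then $\alpha(0)\tilde\alpha(0)=\gamma_j\zeta'(z_j)/2$. Since $|A|^2=|\phi'|\sqrt{\Delta Q}$ on $\Gamma$,
\begin{equation}\label{alpha}
|\alpha(0)|^2=\tfrac12\gamma_j\sqrt a\,|\zeta'(z_j)|^2,\qquad \sqrt a\;\overline{\zeta'(z_j)}\,\tilde\alpha(0)=\overline{\alpha(0)} .
\end{equation}
Let
\[
\beta(w)=\sum_j\gamma_jH(s_j)\frac{w_j}{w-w_j},\qquad \mu=1+\delta\sum_j\gamma_jH(s_j).
\]
On the unit circle, $2\delta\re\beta=1-\mu$. In the estimates below, $|t|$ means $1$ outside the disks $D_j$.

\begin{lemma}\label{lem-match}
There are functions $B,\tilde B$ of $w$, holomorphic on the sphere outside the $l$ disks $|t|\le\epsilon/4$ and equal to $1$ at infinity, and near each cusp there are functions
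\[
e=e_0(\zeta)+te_1(\zeta)=\alpha+O(\delta),\qquad \tilde e=\tilde e_0(\zeta)+t\tilde e_1(\zeta)=\tilde\alpha+O(\delta),
\]
holomorphic for $|t|\le\epsilon$, with the following properties. The functions
\[
B_{\rm loc}=\frac{e_0b_1(k)+te_1b_2(k)}{\alpha},\qquad \tilde B_{\rm loc}=\frac{\tilde e_0b_1(-k)+t\tilde e_1b_2(-k)}{\tilde\alpha}
\]
differ from $B$ and $\tilde B$ by $O(\ee^{-cN})$ for $\epsilon/2\le|t|\le\epsilon$. For $|t|\ge\epsilon/2$,
\begin{equation}\label{Bexp}
B=1+\delta\beta+O(\delta^2/|t|^2),\qquad\tilde B=1-\delta\beta+O(\delta^2/|t|^2),
\end{equation}
and the same expansions hold for $B_{\rm loc}$ and $\tilde B_{\rm loc}$ when $C\delta\le|t|\le\epsilon$.
\end{lemma}

\begin{proof}
Write $e=\alpha v$, and replace $X$ by the matrix $X^\sharp$ of \eqref{sharp} with $\varrho=(\epsilon/4\delta)^2$. By \eqref{bs}, $B_{\rm loc}$ becomes $v+\delta Tv$, where
\[
Tv=\frac{H(s(\zeta))\,e_0}{t\alpha}+O(\delta)\quad\text{on }|t|=2\epsilon .
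\]
The operator $T$ is bounded, uniformly in $N$, from the Hardy spaces of the disks $|t|<2\epsilon$ to $L^2$ of their boundaries. The function $Tv$ is holomorphic for $\epsilon/4<|t|<2\epsilon$.

Cauchy integrals in $w$ split a function on these circles as $\mathcal C_{\rm in}+\mathcal C_{\rm out}$. The first part is holomorphic in the disks, and the second is holomorphic outside and vanishes at infinity. Solve $v=1-\delta\,\mathcal C_{\rm in}Tv$ by a Neumann series and put $B=1+\delta\,\mathcal C_{\rm out}Tv$. Then $B=v+\delta Tv$ on the circles, which continues $B$ to $|t|>\epsilon/4$. By \eqref{sharp}, $B-B_{\rm loc}=O(\ee^{-cN})$ in the stated annuli.

For $v=1$, the leading term of $Tv$ has the principal part $H(s_j)/t$. Since $1/t=\gamma_jw_j/(w-w_j)+O(1)$, the outer part of this leading term is $\beta$. This gives \eqref{Bexp} for $B$, and with \eqref{bs} also for $B_{\rm loc}$. The construction of $\tilde B$ is the same, with $-k$ and $\tilde\alpha$ in place of $k$ and $\alpha$.
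\end{proof}

Define
\begin{align*}
F_{\rm out}&=A\,\phi^n\ee^{N\cQ/2}B,& F_{\rm loc}&=\delta^{-1/2}\,\Pi\,(e_0f+\delta e_1f_2),\\
E_{\rm out}&=\frac{\phi'\,\tilde B}{A\,\phi^{n+1}\ee^{N\cQ/2}},& E_{\rm loc}&=\delta^{-1/2}\,\Pi^{-1}(\tilde e_0g-\delta\tilde e_1g_2).
\end{align*}
At infinity, $F_{\rm out}\sim\kappa_nz^n$ and $E_{\rm out}\sim\kappa_n^{-1}z^{-n-1}$.

By \eqref{bs} and \eqref{Pi}, for large $|k|$ the local functions are given by the outer formulas with $B_{\rm loc},\tilde B_{\rm loc}$ in place of $B,\tilde B$. The only exception is $F_{\rm loc}$ in the lenses. There $f=\ii g_+-\ii g_-$, where $g_\pm$ are the continuations of $g$ across the negative axis. Hence
\[
F_{\rm loc}=F_++F_-\quad\text{in the lenses},
\]
where $F_\pm$ is the outer formula on the branch $t=\pm\ii\sqrt{-\zeta}$. Likewise, the continuations $E_\pm$ of $E_{\rm loc}$ from above and below are given by the outer formula on these branches. The jump of $E_{\rm loc}$ across the real axis, to the left of the cut-off, is the holomorphic function
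\[
J=-\ii\,\delta^{-1/2}\,\Pi^{-1}(\tilde e_0f-\delta\tilde e_1f_2).
\]

Let $\chi_0$ be a fixed cut-off function, equal to $1$ for $|t|\le\epsilon/2$ and supported in $|t|<\epsilon$, at each cusp. Outside the sets $|t|<\epsilon/2$, let $\chi$ be a fixed cut-off function that equals $1$ on $\Omega$ and near $\Gamma$, and vanishes in $S$ outside a thin collar of $\Gamma$. The collar is chosen to avoid the negative axes. Put
\[
F=\chi_0F_{\rm loc}+(1-\chi_0)\chi F_{\rm out},\qquad E=\chi_0E_{\rm loc}+(1-\chi_0)E_{\rm out}.
\]
By Lemma \ref{lem-U}, and because $f,f_2$ are bounded for bounded $k$,
\begin{equation}\label{envelope}
|F|^2\ee^{-NQ}\le C\,\mathcal W,\qquad
\mathcal W=\frac1{\delta+|t|}\sum_\pm\ee^{-cN\left((y-y_\pm)^2+x_+^{m+3/2}\right)}\quad\text{on }\Sigma_N\cap D_j .
\end{equation}
Elsewhere near $\Gamma$ the same holds with $\mathcal W=\ee^{-cN\dist(z,\Gamma)^2}$. The rest of $\Sigma_N$ makes a negligible contribution to $\|F\|^2$. In particular $\|F\|^2=O(\Lambda)$.

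\begin{lemma}\label{lem-correct}
There is a polynomial $F^*=\kappa_nz^n+\cdots$ such that $\|F-F^*\|=O(\ee^{-cN})$, and $F-F^*=O(\ee^{-cN+N\re V/2})$ for bounded $\zeta/\delta^2$.
\end{lemma}

\begin{proof}
We claim that $\dbar F=O(\ee^{-cN+N\check Q/2})$, with bounded support. Factors $\ee^{C/\delta}$ do not affect this bound. Where $\chi\ne1$, every branch of $U$ that occurs is bounded below by a positive constant. Where $\chi=1$ and $\chi_0$ varies, we use Lemma \ref{lem-match}. Such points keep a fixed distance from the negative axis, so in the lenses the second term of $F_++F_-$ is smaller by a factor $\ee^{-cN}$. This proves the claim.

H\"ormander's theorem \cite[Theorem 4.4.2]{Hor}, for the subharmonic weight $(n-1)\check Q$, gives $v$ with $\dbar v=\dbar F$ and
\[
\int_\CC|v|^2\ee^{-(n-1)\check Q}(1+|z|^2)^{-2}\,\dd A\le\int_\CC|\dbar F|^2\ee^{-(n-1)\check Q}\,\dd A=O(\ee^{-cN}).
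\]
Thus $v=O(z^{n-1})$ at infinity, and $F^*=F-v$ is a polynomial of the stated form. The norm bound holds because $(1+|z|^2)^2\ee^{(n-1)\check Q-NQ}\le\ee^{C/\delta}$ on $\Sigma_N$. The pointwise bound follows from the mean value inequality, since $v$ is holomorphic for $|t|<\epsilon/2$.
\end{proof}

\subsection{Contour Integral via Area Integral}

The leading coefficient of a polynomial is a contour integral against $E$. We now spread this integral over a thin layer.

\begin{proposition}\label{prop}
There is a function $G$ on $\Sigma_N$ such that, for all polynomials $q=q_nz^n+\dots+q_0$,
\begin{equation}\label{dual}
\langle q,G\rangle=\Lambda\,q_n/\kappa_n+(\text{negligible})\cdot\|q\|,
\end{equation}
and
\begin{equation}\label{close}
\int_{\Sigma_N}|G-\mu F|\,\big(|G|+|F|\big)\,\ee^{-NQ}\,\dd A\le C\Lambda\,\delta^{1+c}.
\end{equation}
\end{proposition}

\begin{proof}
Put $\rho=\delta^2N^{2\eta}$, where $\eta>0$ is a small constant depending only on $m$.

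\medskip\noindent\textbf{Step 1: Construction.} Let $\Theta$ be the distribution function of the probability density proportional to $\ee^{-v^2}$ on $|v|<\log N$. Let $\sigma$ be the square root of $U$ that is positive in $\Omega$ and smooth across the smooth part of $\Gamma$. In $D_j$ it has the branches $\sigma_\pm=\pm(y-y_\pm)\sqrt{a_\pm}$.

Outside the disks $D_j$, put $\Phi=E\,\Theta(\sqrt N\sigma)$ near $\Gamma$, $\Phi=E$ in the rest of $\Omega$, and $\Phi=0$ in the rest of $S$. In $D_j\cap\{x\le-\rho/2\}$ put
\[
\Phi^{\rm I}=E_+\Theta(\sqrt N\sigma_+)+E_-\Theta(\sqrt N\sigma_-),
\]
where $E_\pm$ now denote the two branches of $E$.

Let $\mathcal I$ be the segment $(-2\rho,\rho)$ of the $x$-axis for even $m$, and $(-2\rho,\omega'\delta^2)$ for odd $m$. Let $\mathcal C(\zeta)=\frac1{2\pi\ii}\int_{\mathcal I}\frac{\dd v}{v-\zeta}$, and let $\mathcal N$ be the probability density proportional to $\ee^{-2aN|\zeta|^2}$ on $|\zeta|\le d_N$. In $D_j\cap\{x\ge-\rho\}$ put
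\[
\Phi^{\rm II}=E+J\cdot(\mathcal C*\mathcal N-\mathcal C).
\]
Since $\mathcal N$ is radial, $\Phi^{\rm II}=E$ at distance more than $d_N$ from $\mathcal I$. The jump of $E$ on $\mathcal I$ is removed, and its contribution to $\partial_{\bar\zeta}\Phi^{\rm II}$ is replaced by
\begin{equation}\label{smear}
\tfrac\ii2\,J\cdot(\dd x|_{\mathcal I}*\mathcal N).
\end{equation}
For odd $m$ this is supported in $\Sigma_N$, by the choice of $\omega'$. In $D_j$ let $\Phi=(1-\chi_1)\Phi^{\rm I}+\chi_1\Phi^{\rm II}$, where $\chi_1(x)$ rises from $0$ to $1$ on $[-\rho,-\rho/2]$ and $\chi_1'=O(1/\rho)$.

The measure $\dbar\Phi$ has three parts. The first consists of \eqref{smear} and the terms in which $\dbar$ falls on $\Theta$ or $\chi_1$. We define $G$ by setting this part equal to $(\pi/\Lambda)\,\overline G\,\ee^{-NQ}$. The second comes from $\dbar\chi_0$, and is $O(\ee^{-cN-N\check Q/2})$ on a bounded set by Lemma \ref{lem-match}. The third is the jump of $E$ on the ray $x>\rho$, present only for even $m$. There $|J|\ee^{NQ/2}\le C\delta^{-1/2}\ee^{-cNx^{m+3/2}}$, which is negligible.

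Since $\Phi=E_{\rm out}$ near infinity, Green's theorem gives $\frac1\pi\int q\,\dbar\Phi=q_n/\kappa_n$. By Lemma \ref{lem-poly}(a),(b), the second and third parts contribute a negligible multiple of $\|q\|$. This proves \eqref{dual}.

\medskip\noindent\textbf{Step 2: Away from the tips.} Consider one layer $|\sqrt N\sigma|<\log N$, outside the disks or in $x\le-\rho/2$, and the corresponding branch of $F$ and $E$. The layer has width $O(d_N)$, and $|t|\ge c\,\delta N^\eta$ in it. On the given branch $\ee^{N(Q-U)}=|\phi^N\ee^{N\cQ/2}|^2$. So, up to negligible errors, the term of $\overline G$ that belongs to this layer is
\begin{equation}\label{Gouter}
\overline{A\,\phi^n\ee^{N\cQ/2}}\;\cdot\tilde B\cdot|\phi|^{-2\nu}\cdot\frac{\sqrt2\,\dbar\sigma\;\phi'}{\phi\,|A|^2},
\end{equation}
with $\tilde B_{\rm loc}$ in place of $\tilde B$ near a cusp.

On $\Gamma$, $\sqrt2\,\dbar\sigma$ is $\sqrt{\Delta Q}$ times the outer unit normal. Hence the last factor in \eqref{Gouter} equals $1$ on $\Gamma$. In the layer it is $1+O(d_N/|t|^2)$, by Lemma \ref{lem-U} and \eqref{form3}. Also $|\phi|-1=O(d_N/|t|)$ in the layer. Therefore $|\phi|^{-2\nu}=1+O(d_N/(\delta|t|))$ and $2\delta\re\beta=1-\mu+O(\delta d_N/|t|^3)$. With \eqref{Bexp} this gives
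\[
\overline{\tilde B}=\mu B+O(\delta^2/|t|^2).
\]
So the term of $G$ in this layer is $\mu$ times the corresponding branch of $F$, with relative error at most
\[
C\log N\,\Big(\frac{\delta^2}{|t|^2}+\frac{N^{-1/10}\delta}{|t|}\Big).
\]
Outside its layer, a branch of $F$ is negligible. Where two layers overlap, we add the two estimates. Each branch obeys \eqref{envelope}, and integrating $\mathcal W$ across the layers leaves $O(\Lambda)\,\dd|t|$ near a cusp and $O(\Lambda)|\dd z|$ elsewhere. The contribution to \eqref{close} is thus
\[
O\big(\Lambda\delta\,(N^{-\eta}+N^{-1/10})\log^2N\big).
\]

\medskip\noindent\textbf{Step 3: At the tips.} It remains to treat $D_j\cap\{x\ge-\rho\}$. By \eqref{envelope}, only the rectangle $|x|\le\rho$, $|y|\le Cd_N$ matters. Put $\varepsilon=N^{C\eta}(\delta+N^{-1/10})$, where $C$ depends only on $m$ and may grow from line to line.

By \eqref{bs}, $f$ and $f_2$ are $O(N^{C\eta})$ when $(\xi,s)$ is within $N^{-C\eta}$ of the real values that occur in the rectangle. Cauchy's estimates give the same kind of bound for their derivatives. In the rectangle, $\im\xi=O(N^{-1/10}\log N)$, $s(\zeta)-s_j=O(\rho)$ and $\nu\lambda(\zeta)=O(\rho/\delta)$. Together with \eqref{form2} this yields
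\begin{align*}
F&=\delta^{-1/2}w_j^{\nu}\,\ee^{NV/2}\big(\alpha(0)f(x/\delta^2;s_j)+O(\varepsilon)\big),\\
J&=-\ii\,\delta^{-1/2}w_j^{-\nu}\,\ee^{-NV/2}\big(\tilde\alpha(0)f(x/\delta^2;s_j)+O(\varepsilon)\big),\\
NR&=2aNy^2+O(\varepsilon).
\end{align*}
At distance more than $d_N$ from the ends of $\mathcal I$, the convolution in \eqref{smear} is $\sqrt{2aN/\pi}\,\ee^{-2aNy^2}$. The truncation error here is negligible even after multiplication by $\ee^{NR/2}$. So \eqref{smear} contributes to $\overline G$ the term
\[
\ii\sqrt a\;\overline{\zeta'}\,J\,\ee^{N\re V}\big(1+O(\varepsilon)\big).
\]
The function $f(x/\delta^2;s_j)$ is real. By \eqref{alpha}, this term equals $\overline F+O(\varepsilon\,\delta^{-1/2}\ee^{N\re V/2})$.

On $-\rho\le x\le-\rho/2$ we have $N\sigma_\pm^2=2aNy^2+O(\varepsilon)$ in the rectangle. Hence both $\Phi^{\rm I}-E$ and $\Phi^{\rm II}-E$ are $O\big((|E_+|+|E_-|)\,\ee^{-2aNy^2}\big)$ there, and they vanish for larger $|y|$. The term with $\chi_1'$ has relative size $N^{-1/2}/\rho$, and is absorbed in the error above. The term $(1-\chi_1)\dbar\Phi^{\rm I}$ was handled in Step 2.

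We also have $\mu=1+O(\delta)$. The rectangle therefore contributes to \eqref{close} at most
\[
C\varepsilon N^{C\eta}\,\delta^{-1}\rho\,N^{-1/2}=O\big(\Lambda\delta\,\varepsilon N^{C\eta}\big),
\]
apart from the $d_N$-neighborhood of the right end of $\mathcal I$. That neighborhood contributes $O(\Lambda\delta\cdot d_N/\delta^2)$ for odd $m$, and a negligible amount for even $m$. Taking $\eta$ small proves \eqref{close}.
\end{proof}

\subsection{End of the Proof}

By the Riesz representation theorem, we can change $G$ by a polynomial of negligible norm so that \eqref{dual} is exact. Let $q=F^*-\kappa_np_n$. It has degree less than $n$, so it is orthogonal to both $p_n$ and $G$. Hence $\|q\|^2=\langle q,F^*-G/\mu\rangle$. By \eqref{close} and Lemma \ref{lem-correct},
\begin{equation}\label{qsmall}
\|q\|^2\le\|F^*-G/\mu\|^2=O(\Lambda\delta^{1+c}).
\end{equation}
Since $\langle F^*,G\rangle=\Lambda$, the same estimates give
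\[
\kappa_n^2h_n=\|F^*\|^2-\|q\|^2=\frac\Lambda\mu+\langle F^*,F^*-G/\mu\rangle-\|q\|^2=\frac\Lambda\mu+O(\Lambda\delta^{1+c}).
\]
This is \eqref{norm}.

For bounded $\xi$, Lemma \ref{lem-poly}(c) and \eqref{qsmall} give $q\,\ee^{-NV/2}=O(\delta^{-1/2+c/2})$. Lemmas \ref{lem-match} and \ref{lem-correct} give
\[
F^*\ee^{-NV/2}=\delta^{-1/2}w_j^\nu\big(\alpha(0)f(\xi;s_j)+O(\delta^c)\big).
\]
With \eqref{norm}, these prove \eqref{local} for a smaller $c$. The statement on zeros follows from Hurwitz's theorem. \qed

\section{Proof of Theorem \ref{thm3}}

Take logarithms in \eqref{norm} and sum over the degrees between $N$ and $n$. There are $O(1/\delta)$ terms, and consecutive values of $s_j$ differ by $\gamma_j\delta$. The Riemann sums of $H$ give \eqref{partition}.

The gas is determinantal, with kernel $K_n(z,z')=\sum_{i<n}p_i(z)\overline{p_i(z')}/h_i$ relative to the measure in \eqref{orth}. Near $z_j$ put
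\[
\widehat K_n(z,z')=\delta^2N^{-1/2}K_n(z,z')\,\ee^{-NV(z)/2-N\overline{V(z')}/2},
\]
and let $\xi=\zeta(z)/\delta^2$ and $\xi'=\zeta(z')/\delta^2$ range over a compact set.

On the diagonal, the part of $K_n$ with $i\le N-L'/\delta$ is the supremum of $|q(z)|^2/\|q\|^2$ over polynomials of these degrees. By Lemma \ref{lem-poly}(c) and the Cauchy--Schwarz inequality, this part contributes $O(\ee^{-cL'})$ to $\widehat K_n$, uniformly in $N$ and $L'$. For fixed $L'$, the remaining terms form a Riemann sum by \eqref{local}. By \eqref{alpha}, they converge to
\[
|\zeta'(z_j)|^2\sqrt{2a/\pi}\cdot\frac1{4\pi}\int_{-\gamma_jL'}^sf(\xi;s')f(\overline{\xi'};s')\,\dd s' .
\]
The tail bound also shows that this integral converges locally uniformly as $L'\to\infty$. Hence
\[
\widehat K_n\to|\zeta'(z_j)|^2\sqrt{2a/\pi}\;\mathbb K(\xi,\overline{\xi'})\qquad\text{locally uniformly}.
\]

Now pass to the real coordinates $(\xi,\upsilon)$ of Theorem \ref{thm3}. For bounded $\xi$ and $\upsilon$, we have $y/\delta^2\to0$, and $NR\to\upsilon^2/2$ by \eqref{form2}. The area element is $\delta^2\,\dd\xi\,\dd\upsilon/(2\sqrt{aN}\,|\zeta'|^2)$. The phases $\ee^{\ii N\im V/2}$ cancel in the determinants. This proves the convergence of the correlation functions.

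For the last claim we bound the one-point density in $(\xi,\upsilon)$ on $\{\xi>\xi_0\}$. If $\xi\le1$ and $|y|\le\delta^2$, Lemma \ref{lem-poly}(c) and \eqref{form2} give the bound $C\ee^{-c\upsilon^2}$. If $\xi\le1$ and $|y|>\delta^2$, the same bound follows from the first estimate in Lemma \ref{lem-poly}(b) and \eqref{lower}, since $\upsilon^2\ge cN^{1/5}$ there. If $\xi>1$, then $|\phi'|/(1-|\phi|^{-2})\le C\delta^{-2}$. The second estimate in Lemma \ref{lem-poly}(b) and \eqref{lower} then give the bound $C\exp(-c\upsilon^2-c\xi^{m+3/2})$.

By Hadamard's inequality, the inclusion--exclusion series for the gap probability converges term by term under an integrable majorant. After integration in the variables $\upsilon_i$, its limit is the Fredholm series of $\det(1-\mathbb K)_{L^2(\xi_0,\omega)}$. \qed

\end{document}
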